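# Frobenius twists and the Yang–Baxter equation: noetherianity and a Jordan decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quadratic algebra of every involutive or Hecke solution of the Yang–Baxter equation of type $GL_n$ is a noetherian domain, with no assumption on the shape of its relations. We show that every complex involutive solution of this type is obtained from a deformation of the flip by a twist on a finite extension of a torus. Along the way we answer the torus question and prove the unipotency conjecture of Etingof and Gelaki. The main new tool is a pigeonhole argument applied to Frobenius twists over a finite field.

## 1. Introduction

Let $V$ be an $n$-dimensional space over a field $k$, and let $q\in k^\times$. A *Hecke symmetry* is an operator $R$ on $V\otimes V$ with
$$R_{12}R_{23}R_{12}=R_{23}R_{12}R_{23},\qquad (R-q)(R+1)=0 .$$
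For $q=1$ it is an *involutive solution*. Its *Yang–Baxter algebra* is $A(R)=T(V)/(\operatorname{im}(R-q))$.

The Hecke algebra $\mathcal H_m$, with standard basis $h_w$, acts on $V^{\otimes m}$. Put $y_m=\sum_w(-q)^{-l(w)}h_w$ and $[i]=1+q+\dots+q^{i-1}$. We say that $R$ has *type $GL_n$* if $[i]\ne0$ for $1\le i\le n$, and $y_i$ has rank $\binom ni$ on $V^{\otimes i}$ for $i\le n+1$.

A *twist* (Hopf 2-cocycle) of an affine algebraic group $G$ is an invertible $J\in(\mathcal O(G)\otimes \mathcal O(G))^*$ whose action on tensor products makes the forgetful functor on $\operatorname{Rep}G$ into a monoidal functor $F_J$. On each $G$-module it gives an involutive solution $R_J=J^{-1}\tau J$, where $\tau$ is the flip. A twist is *minimal* if the bilinear form $J_{21}^{-1}J$ is nondegenerate. Over $\mathbb C$, every twist is gauge equivalent to a minimal twist of a closed subgroup, its *support* [G1, Thm. 3.1].

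### Previous results

Artin–Schelter (AS) regular algebras are conjectured to be noetherian domains. This is known in dimension at most 3 [ATV]. Gateva-Ivanova and Van den Bergh proved it for Yang–Baxter algebras with quantum binomial relations [GV]. Gateva-Ivanova showed that, among quantum binomial algebras, the Yang–Baxter algebras are exactly the regular PBW algebras, and exactly those with Hilbert series $(1-t)^{-n}$ [GI]. For general Hecke symmetries, Koszulity and Hilbert series are understood [Gur, Hai, Skr], but to my knowledge noetherianity and the domain property were not.

The one-sided twisted algebra $\mathcal O(G)_J$ was known to be noetherian for connected solvable $G$ [G3], and the twisted Hopf algebra $\mathcal O(G)^J$ for connected nilpotent $G$ [G2].

Etingof and Gelaki asked whether a reductive group with a minimal twist must have a torus as identity component [EG, Question 7.2]. They also conjectured that the squared antipode of $\mathcal O(G)^J$ is always unipotent [EG, §6]. Both statements were known for deformations of the trivial twist [G4, EG], and the first also for invariant twists. The general question is listed as open in [G4].

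### New results

**Theorem A.**

1. Let $R$ be a Hecke symmetry of type $GL_n$ over any field. Then $A(R)$ is a left and right noetherian domain with Hilbert series $(1-t)^{-n}$. It is AS regular of dimension $n$, and its graded modules satisfy the Auslander and Cohen–Macaulay conditions. If $k$ is finite, $A(R)$ is a finite module over its centre.
2. Let $R$ be any Hecke symmetry, with $\operatorname{char}k=0$ and all $[i]\ne0$. The following are equivalent:
   - (a) $R$ has type $GL_n$;
   - (b) $A(R)$ is AS regular;
   - (c) $A(R)$ has finite global dimension and polynomial growth;
   - (d) $A(R)$ has Hilbert series $(1-t)^{-n}$.

**Theorem B.** If a complex reductive group has a minimal twist, then its identity component is a torus.

**Theorem C.** Up to conjugation by $GL(V)$, the complex involutive solutions of type $GL_n$ are exactly the operators
$$R=J_0^{-1}R_uJ_0,$$
where

- $J_0$ is a minimal twist of a closed subgroup $K\subset GL(V)$ whose identity component is a torus;
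- $R_u$ is an involutive solution commuting with the diagonal action of $K$;
- $\lambda(s)R_u\lambda(s)^{-1}\to\tau$ as $s\to0$, for some cocharacter $\lambda$ of $GL(V)$ centralizing $K$.

Both ingredients belong to existing theories. The twists $J_0$ are classified in [G4]. Deformations of the flip are the subject of the quantization theory of classical $r$-matrices [Dr, EK].

**Corollary D.** Let $J$ be a twist of a complex affine algebraic group $G$.

1. For every finitely generated commutative rational $G$-algebra $C$, the algebra $F_J(C)$ is noetherian. In particular, $\mathcal O(G)_J$ and $\mathcal O(G)^J$ are noetherian.
2. The squared antipode of $\mathcal O(G)^J$ is unipotent on every finite-dimensional subcoalgebra. This also holds for pro-algebraic $G$.

**Corollary E.** If a compact Lie group acts ergodically and with full multiplicity on a factor, then its identity component is abelian.

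Wassermann proved that $SU(2)$, $SU(2)\times SU(2)$ and $SU(3)$ have no such action [Was]. We do not treat ergodic actions of smaller multiplicity, nor regular algebras that do not come from the Yang–Baxter equation.

## 2. Fibre functors and Galois objects

Let $\mathcal O$ be one of the following bialgebras.

- $\mathcal O=k[t_{ij}]$, the functions on $n\times n$ matrices. Here $G=GL_n$, the comodules are the polynomial representations, and $E$ is the natural module.
- $\mathcal O=\mathcal O(G)$ for an affine algebraic group $G$. Here $E$ is a faithful module, and $\det$ will mean the trivial module.

A *classical fibre functor* is an exact $k$-linear monoidal functor $F$ from finite-dimensional right $\mathcal O$-comodules to vector spaces, with $\dim FW=\dim W$. We extend it to all comodules by direct limits. It takes comodule algebras to algebras.

Put $B_+=F(\mathcal O)$. The coaction $W\to W\otimes\mathcal O$ is a comodule map when the second $W$ is given the trivial coaction. Applying $F$ gives a map $Z_W:FW\to W\otimes B_+$, which we regard as a square matrix over $B_+$. For morphisms $f:W\to W'$ we have
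$$fZ_W=Z_{W'}F(f),\qquad Z_{W\otimes W'}=(Z_W)_1(Z_{W'})_2. \tag{1}$$
The entries of $Z_W$ span the image under $F$ of the coefficient space of $W$.

The multiplication maps $\det\otimes\mathcal O\to\mathcal O$ and $\mathcal O\otimes\det\to\mathcal O$ are injective and have the same image. So $d=Z_{\det}$ is a normal non-zero-divisor. Put $B=B_+[d^{-1}]$.

The map $\beta=Z_{\mathcal O}$ extends to a coaction $B\to\mathcal O(G)\otimes B$. The corresponding action by algebra automorphisms is $g\cdot Z_W=g^{-1}Z_W$.

**Lemma 2.1.** Each $Z_W$ and its transpose are invertible over $B$. Moreover $B$ is a *$G$-Galois object*, that is, the map
$$B\otimes B\to\mathcal O(G)\otimes B,\qquad b\otimes b'\mapsto\beta(b)(1\otimes b')$$
is bijective.

*Proof.* For large $N$, $W'=W^*\otimes\det^N$ is an $\mathcal O$-comodule. The natural maps $e:W'\otimes W\to\det^N$ and $i:\det^N\to W\otimes W'$ have $(1\otimes e)(i\otimes1)$ invertible. Hence $F(e)$ and $F(i)$ are given by invertible scalar matrices $P$ and $Q$. By (1),
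$$Z_{W'}^{\,t}Z_W=d^NP,\qquad Z_WQZ_{W'}^{\,t}=d^N .$$
So $Z_W$ and $Z_{W'}^{\,t}$ are invertible. Exchanging $W$ and $W'$ shows that $Z_W^{\,t}$ is invertible.

On $B_+\otimes B$, the Galois map is the right $B$-linear extension of $Z_{\mathcal O}$. It is therefore a bijection onto $\mathcal O\otimes B$. Now invert $d$. ∎

We use three standard properties of a Galois object $B'$ for an affine group scheme $K$ (see [Sch]).

- **(G1)** $B'^K=k$. For each $K$-module $U$, the map $(U\otimes B')^K\otimes B'\to U\otimes B'$ is bijective. The functor $U\mapsto(U\otimes B')^K$ is exact and monoidal.
- **(G2)** $B'$ has no nonzero proper $K$-stable ideal.
- **(G3)** If $h_i\in\mathcal O(K)^*$ are linearly independent, $b_i\in B'$, and $\sum_i b_i\,(h_i\cdot b)=0$ for all $b\in B'$, then all $b_i=0$.

The last is immediate from surjectivity of the Galois map. By (G1) and Lemma 2.1, $Z_W$ identifies $FW$ with $(W\otimes B)^G$. In particular, a classical fibre functor on polynomial representations extends to one on $\operatorname{Rep}GL_n$.

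Put $r_{W,U}=\tau\circ F(\tau_{W,U})\in\operatorname{End}(FW\otimes FU)$. By (1),
$$(Z_W)_1(Z_U)_2=(Z_U)_2(Z_W)_1\,r_{W,U}. \tag{2}$$
The *legs* of $r_{W,U}$ are the operators $(1\otimes\xi)(r_{W,U})$ on $FW$, for $\xi\in\operatorname{End}(FU)^*$. The legs of $r_{W,E}$ make every $FW$ a module over the tensor algebra of $\operatorname{End}(FE)^*$. We call this its *$R$-module* structure.

**Lemma 2.2.** If $\varphi:FW\to FW'$ is an $R$-module map, then the entries of $\zeta=Z_{W'}\varphi Z_W^{-1}$ are central in $B$.

*Proof.* Using (2) twice,
$$\zeta_1(Z_E)_2(Z_W)_1r_{W,E}=(Z_{W'})_1(Z_E)_2\varphi_1=(Z_E)_2(Z_{W'})_1r_{W',E}\,\varphi_1=(Z_E)_2\zeta_1(Z_W)_1r_{W,E}.$$
So the entries of $\zeta$ commute with those of $Z_E$, and hence with those of $Z_E^{-1}$. These generate $B$, because the coefficients of $E$ and $E^*$ generate $\mathcal O(G)$. ∎

**Lemma 2.3.** A twist $J$ of $G$ is minimal if and only if, for $F=F_J$ and every $W$, the algebra $\mathfrak a_W$ generated by the legs of $r_{W,E}$ is the image of $\mathcal O(G)^*$ in $\operatorname{End}W$.

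*Proof.* The operator $r_{W,U}$ is the action of $J_{21}^{-1}J$. So minimality says that, for each $W$, the legs of all the $r_{W,U}$ span that image. It remains to see that all these legs lie in $\mathfrak a_W$, and that they span an algebra.

Legs for $U\otimes U'$ span the products of legs for $U$ and $U'$. Legs for a subquotient of $U$ are legs for $U$. By naturality with respect to evaluation, legs for $E^*$ are legs of $r_{W,E}^{-1}$, and this inverse lies in the finite-dimensional algebra $\mathfrak a_W\otimes\operatorname{End}FE$. Finally, $E$ and $E^*$ generate $\operatorname{Rep}G$. ∎

## 3. Finite fields

**Theorem 3.1.** Let $k$ be finite, and let $F$ be a classical fibre functor on polynomial representations of $GL_n$. Then $B$ is a finite module over a finitely generated central subalgebra.

*Proof.* Let $p=\operatorname{char}k$. Let $E^{(a)}$ be the Frobenius twist of $E$, with coefficient matrix $(t_{ij}^{p^a})$. Every $F(E^{(a)})$ is an $R$-module of dimension $n$. A finitely generated algebra over a finite field has only finitely many modules of dimension $n$, up to isomorphism. So there is an $R$-module isomorphism $\varphi:F(E^{(a)})\to F(E^{(b)})$ with $a<b$. By Lemma 2.2,
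$$Z_{E^{(b)}}=\zeta\, Z_{E^{(a)}}\varphi^{-1}, \tag{3}$$
where the entries of $\zeta$ generate a central subalgebra $\mathcal Z$ of $B$.

Write $B_m=F(\mathcal O_m)$, where $\mathcal O_m$ is the component of degree $m$. For $m>m_0:=n^2(p^b-1)$, each monomial of degree $m$ is divisible by some $t_{ij}^{p^b}$. By exactness, $B_m$ is spanned by products of entries of $Z_{E^{(b)}}$ with elements of $B_{m-p^b}$. Then (3) gives
$$B_m\subset\mathcal Z B_{m-p^b+p^a}.$$
By induction, $B_+\subset\mathcal ZB_{\le m_0}$.

Conjugation by $d$ permutes the finite generating set $B_1$ of $B_+$, so some power $d^s$ is central. Thus $B=\mathcal Z[d^{-s}]\,B_{\le m_0}$. ∎

For the forgetful functor, $\zeta$ is essentially the Lang map.

**Corollary 3.2.** In this situation, $F(S(W))$ is left and right noetherian and satisfies a polynomial identity (PI), for every $W$.

*Proof.* By Theorem 3.1, $B$ has a nonzero finite-dimensional quotient $D$. Put $A=F(S(W))$. The map $Z_{S(W)}$ induces an algebra homomorphism $\iota:A\to S(W)\otimes D$. By Lemma 2.1, $a\otimes\delta\mapsto\iota(a)\delta$ is a bijection $A\otimes D\to S(W)\otimes D$. In particular $\iota$ is injective, so $A$ is PI.

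Let $I$ be a right ideal of $A$. Each $x\in W$ is central in $S(W)\otimes D$ and lies in $\iota(A)D$. Therefore
$$\iota(I)Dx=\iota(I)xD\subset\iota(I)D.$$
So $I\mapsto\iota(I)D\cong I\otimes D$ embeds the right ideals of $A$ into those of the noetherian ring $S(W)\otimes D$. For left ideals, use the invertibility of the transposes. ∎

We next construct a fibre functor from $R$. Let $k$ be finite, let $\ell$ be the multiplicative order of $q$, and let $\mathcal P_q$ be the braided category of polynomial modules for the Dipper–Donkin quantum group $GL_n$. Its natural module $E$ carries the standard Hecke symmetry $R_{\rm st}$, with $A(R_{\rm st})=k[e_1,\dots,e_n]$. For $q=1$ this is the usual category with the flip. We need the following known facts.

- **(Q1)** The map $\mathcal H_m\to\operatorname{End}_{\mathcal P_q}(E^{\otimes m})$ is surjective [DPS]. Its kernel is zero for $m\le n$, and is generated by $y_{n+1}$ otherwise [Här].
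- **(Q2)** $\mathcal P_q$ is a highest weight category in each degree. Its tilting modules form a monoidal subcategory $\mathcal T$, consisting of the summands of sums of tensor products of the $\bigwedge^iE$ [Don, §3.3]. Consequently $K^b(\mathcal T)\to D^b(\mathcal P_q)$ is a monoidal equivalence. By highest weights, the $\bigwedge^iE$ generate the split Grothendieck ring of $\mathcal T$.
- **(Q3)** For each $M\in\mathcal P_q$ there is a nonzero $N\in\mathcal T$ with $M\otimes N\in\mathcal T$.
- **(Q4)** Quantum Frobenius gives an exact, monoidal, dimension-preserving functor $\mathcal P_1\to\mathcal P_q$. It takes the symmetric algebra of the natural module to $k[e_1^\ell,\dots,e_n^\ell]$ [DD; Don, Ch. 3].

For (Q3), take the Steinberg module $N=\nabla\big((\ell p^s-1)(n-1,\dots,1,0)\big)$ with $s$ large. It is simple [Don, §3.2], hence tilting. The tensor identity and Kempf vanishing give good filtrations on $M\otimes N$ and on its dual, as in [Jan, II.E.8].

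**Proposition 3.3.** If $R$ has type $GL_n$ over a finite field, there is an exact, monoidal, dimension-preserving functor $F:\mathcal P_q\to\mathrm{Vec}$ with $FE=V$ and $F(R_{\rm st})=R$.

*Proof.* By (Q1), $E^{\otimes m}\mapsto V^{\otimes m}$ defines a monoidal functor. For $i\le n$, the element $y_i$ is a nonzero multiple of an idempotent, with image $\bigwedge^iE$. So the functor extends to $\mathcal T$ by taking sums and summands. It preserves the dimensions of the $\bigwedge^iE$, and hence all dimensions by (Q2).

Applying it to complexes gives a monoidal triangulated functor $F:D^b(\mathcal P_q)\to D^b(\mathrm{Vec})$. Take $M$ and $N$ as in (Q3). Then $FM\otimes FN$ has cohomology only in degree $0$, and $FN$ is a nonzero vector space. So $FM$ has cohomology only in degree $0$. Thus $F$ is exact on $\mathcal P_q$, and Euler characteristics give $\dim FM=\dim M$. ∎

This use of Steinberg modules comes from the theory of abelian envelopes [CEH].

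## 4. Proof of Theorem A

We use the theorem of Stafford and Zhang [SZ]: *a connected graded noetherian PI algebra of finite global dimension is an Auslander regular, Cohen–Macaulay domain, and is finite over its centre.* Write $A=A(R)$.

**Finite fields.** Take $F$ from Proposition 3.3. By exactness, $A=F(k[e_1,\dots,e_n])$, so $A$ has Hilbert series $(1-t)^{-n}$. Applying $F$ to the Koszul complex shows that $A$ has global dimension $n$.

The subalgebra $A'=F(k[e_1^\ell,\dots,e_n^\ell])$ is noetherian and PI, by (Q4) and Corollary 3.2. Exactness also gives $A=A'A_{\le n\ell}=A_{\le n\ell}A'$. So $A$ is noetherian, and it is PI by [MR, 13.4.9]. Hence [SZ] applies. It also applies to $A\otimes k'$ for every extension field $k'$, since this algebra is again finite over a finitely generated centre.

**Arbitrary fields.** As in [ATV], we specialize to a finite field. Let $\Lambda\subset k$ be the subring generated by the entries of $R$, by $q^{\pm1}$, and by the $[i]^{-1}$ for $i\le n$. Its residue fields at maximal ideals are finite. Each reduction of $R$ has type $GL_n$, because an idempotent matrix over a domain has constant rank.

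Form $A_\Lambda$ by the same presentation as $A$. Its degree $m$ part has fibre dimension $\binom{n+m-1}{m}$ at every closed point of $\operatorname{Spec}\Lambda$. Closed points are dense, so the same holds at the generic point.

Choose a maximal ideal $\mathfrak m\subset\Lambda$ and a valuation ring $\mathfrak o$ of $k$ dominating $\Lambda_{\mathfrak m}$. Then $A_{\mathfrak o}$ has free graded components. Its reduction $\bar A$ modulo the maximal ideal of $\mathfrak o$ is one of the algebras just treated.

A subspace $U\subset A_m$ has the same dimension as the image of $U\cap A_{\mathfrak o}$ in $\bar A_m$. So a strictly ascending chain of graded one-sided ideals of $A$ gives such a chain in $\bar A$. Hence $A$ is noetherian. Every nonzero homogeneous element of $A$ has a scalar multiple with nonzero reduction, so $A$ is a domain.

Let $M\neq0$ be a finitely generated graded $A$-module. The $A_{\mathfrak o}$-span of a finite homogeneous generating set is free over $\mathfrak o$ in each degree. Its reduction $\bar M$ has the same Hilbert series as $M$. By Nakayama's lemma, the minimal resolution of $\bar M$ lifts to $A_{\mathfrak o}$. Hence $\operatorname{pd}M\le n$ and
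$$\dim\operatorname{Ext}^i_A(M,A)_j\le\dim\operatorname{Ext}^i_{\bar A}(\bar M,\bar A)_j .$$
Put $g=\operatorname{GKdim}M$. It follows that $\operatorname{Ext}_A^i(M,A)$ vanishes for $i<n-g$ and always has GK dimension at most $n-i$.

The alternating sum of the Hilbert series of these Ext modules is $(-t)^{-n}H_M(1/t)$, which has a pole of order $g$ at $1$. Therefore $\operatorname{Ext}_A^{n-g}(M,A)\ne0$. This is the Cohen–Macaulay condition, and with the bound on GK dimension it gives the Auslander condition. Taking $M=k$ gives AS regularity. This proves part 1.

**Part 2.** Here $A$ is Koszul with $\operatorname{Tor}^A_i(k,k)\cong\operatorname{im}y_i$ [Gur, Skr]. So $H_A(t)P(-t)=1$, where $P(t)=\sum_i\operatorname{rank}(y_i)t^i$. This gives (d)⇒(a). Part 1 gives (a)⇒(b), and (b)⇒(c) is part of the definition.

Assume (c). Then $P$ is a polynomial, and $P(t)=\prod_j(1+\alpha_jt)$ with $\alpha_j>0$ by [Hai]. Polynomial growth forces $\alpha_j\le1$, while $\prod\alpha_j$ is a positive integer. So all $\alpha_j=1$. Since $\sum\alpha_j=n$, (d) follows. ∎

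## 5. Proof of Theorem B

**Proposition 5.1.** For each $n$ there are constants $p_0(n)$ and $c(n)$ with the following property. Let $F$ be a classical fibre functor on polynomial representations of $GL_n$ over a finite field of characteristic $p>p_0(n)$. Extend scalars to the algebraic closure $k$. If the $R$-module $FE$ is semisimple, then every composition factor of every $R$-module $F(E^{\otimes m})$ has dimension at most $c(n)$.

*Proof.* **Step 1: a finite group scheme.** This step follows Movshev's approach to finite groups [Mov].

The nilradical of $B$ is stable under $GL_n(k)$. Since $GL_n$ is smooth, it vanishes by (G2). By Theorem 3.1, $B$ is then semiprime and finite over its finitely generated centre. So it is Azumaya over a nonempty open subset of the spectrum of the centre. Choose a maximal ideal $\mathfrak m$ of the centre such that $D=B/\mathfrak mB$ is a matrix algebra over $k$.

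Let $K\subset GL_n$ be the scheme-theoretic stabilizer of the point $\mathfrak m$. Its ideal is generated by $(1\otimes\mathrm{ev}_{\mathfrak m})\beta(\mathfrak m)$. Dividing both factors of $B\otimes B$ by $\mathfrak m$ therefore turns the Galois map into a bijection $D\otimes D\to\mathcal O(K)\otimes D$. So $K$ is finite and $D$ is a $K$-Galois object.

Write $z_W$ for $Z_W$ modulo $\mathfrak m$. By (G1), it identifies $FW$ with $(W\otimes D)^K$. A $K$-submodule $U\subset W$ thus determines a subspace $\Phi(U)\subset FW$ of the same dimension, with
$$z_W(\Phi(U)\otimes D)=U\otimes D.$$
By (2), $r_{W,E}=(z_W)_1^{-1}(z_E)_2^{-1}(z_W)_1(z_E)_2$. This operator preserves $\Phi(U)\otimes FE\otimes D$, so $\Phi(U)$ is an $R$-submodule. It therefore suffices to bound the dimensions of the simple $K$-modules.

Moreover, $E$ is a semisimple $K$-module. Given a submodule $U\subset E$, choose an $R$-linear projection $\varphi$ of $FE$ onto $\Phi(U)$. By Lemma 2.2, $\zeta=z_E\varphi z_E^{-1}$ has entries in $k$, and it is a projection onto $U$. The action of $K$ on its entries is trivial, and is also given by $\zeta\mapsto g^{-1}\zeta g$. So $\zeta$ is $K$-linear.

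**Step 2: $L=\operatorname{Lie}K$ is abelian.** Let $\mathfrak s=[L,L]$, let $\mathfrak r$ be its orthogonal for the Killing form of $L$, and let $\mathfrak n=[L,\mathfrak r]$. For Lie subalgebras of $\mathfrak{gl}_n$ in characteristic zero, the following facts are classical.

- Every product of $n$ matrices from $\mathfrak n$ is zero.
- If $\mathfrak n=0$, then $\mathfrak s$ is perfect, has nondegenerate Killing form, and has $H^2(\mathfrak s,k)=0$.

For fixed $n$ these are first-order statements about an algebraically closed field. So they also hold for $p>p_0(n)$, where we take $p_0(n)\ge\max(n,2)$.

The spaces $\mathfrak s$ and $\mathfrak n$ are $K$-submodules of $L$. For a simple $K$-submodule $U\subset E$, the submodule $\mathfrak nU$ is proper by nilpotency, hence zero. As $E$ is semisimple, $\mathfrak n=0$.

The Lie algebra $\mathfrak s$ acts on $D$ by inner derivations. Since $H^2(\mathfrak s,k)=0$, this action lifts to a Lie homomorphism $\rho:\mathfrak s\to D$. The map $\rho$ is $K$-equivariant, because $\mathfrak s$ is perfect and $\rho([x,y])$ is the commutator of arbitrary lifts of $x$ and $y$.

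Let $x_i$ and $x^i$ be dual bases of $\mathfrak s$ for its Killing form. Then $\sum\rho(x_i)\rho(x^i)$ lies in $D^K=k$. Expanding commutators now gives
$$\Big(\sum_i x_ix^i\Big)\cdot b=2\sum_i\rho(x_i)\,(x^i\cdot b)\qquad(b\in D).$$
If $\mathfrak s\ne0$, then $\sum x_ix^i$ and the $x^i$ are linearly independent in the restricted enveloping algebra $u(L)\subset\mathcal O(K)^*$, by the PBW theorem. This contradicts (G3). So $\mathfrak s=0$.

**Step 3: $T=K^0$ is diagonalizable.** The unital associative algebra generated by $L$ in $\operatorname{End}E$ is commutative and $K$-stable. As $p>n$, its nilradical is the kernel of the trace form, so it is $K$-stable too. The nilradical therefore kills every simple submodule of $E$, and vanishes.

Hence $L$ has no nonzero nilpotent element, and $K$ contains no $\alpha_p$. By [DG, IV, §3, 3.7], $T$ is diagonalizable. We have $K=T\rtimes\Gamma$ with $\Gamma=K(k)$.

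**Step 4: the group $\Gamma$.** Let $\Gamma_0\subset\Gamma$ be the subgroup preserving each $T$-weight space of $E$. It centralizes $T$ and has index at most $n!$. We claim that $\Gamma_1=[\Gamma_0,\Gamma_0]$ has order prime to $p$.

Each $\gamma\in\Gamma$ acts on $D$ as conjugation by a unit $\tilde\gamma$, unique up to a scalar. Since $\tilde\gamma^{-1}(\gamma\cdot b)=b\tilde\gamma^{-1}$, property (G3) shows that lifts of distinct elements are linearly independent.

For $\gamma\in\Gamma_0$ the line $k\tilde\gamma$ is $T$-stable, and its weight is additive in $\gamma$. So $\tilde\gamma$ is $T$-invariant for $\gamma\in\Gamma_1$. An element of order $p$ has a unique lift with $\tilde\gamma^p=1$. The sum of these lifts, over all elements of order $p$ in $\Gamma_1$, is invariant under both $T$ and $\Gamma$. It is therefore a multiple of $1$. By linear independence the sum is empty, which proves the claim.

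Jordan's theorem holds for finite linear groups of order prime to $p$. So the solvable radical $\Sigma$ of $\Gamma_1$ has index bounded in terms of $n$. The kernel of $\Gamma_0\to\operatorname{Aut}(\Gamma_1/\Sigma)$ is then solvable and of bounded index. By Mal'cev's theorem on solvable linear groups, it has a triangularizable subgroup $\Gamma_2$ of bounded index.

Simple $T\times\Gamma_2$-modules are one-dimensional. A simple $K$-module is spanned by the $\Gamma$-translates of such a line, so its dimension is at most $[\Gamma:\Gamma_2]$. ∎

*Proof of Theorem B.* Let $J$ be a minimal twist of a reductive group $G$. Choose a faithful self-dual module $E$, of dimension $n$. The solution $R_J$ on $E$ has type $GL_n$. By Lemma 2.3, the $R$-submodules of $F_J(E^{\otimes m})$ are its $G$-submodules. In particular, $F_JE$ is a direct sum of simple $R$-modules.

Suppose that $G^0$ is not a torus. Then $G$ has a simple module of dimension greater than $c(n)$, and it occurs in some $E^{\otimes m}$. Fix this $m$.

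The $R$-module structures on $F_JE$ and $(F_JE)^{\otimes m}$ are polynomial in the entries of $R_J$. Choose bases adapted to their decompositions into simple modules. By Burnside's theorem, absolute simplicity of each summand is expressed by the nonvanishing of a determinant.

Choose a finitely generated subring of $\mathbb C$ over which $R_J$ and these bases are defined, and in which these determinants and $p_0(n)!$ are invertible. Reduce modulo a maximal ideal. Proposition 3.3, with $q=1$, gives a fibre functor that contradicts Proposition 5.1. ∎

## 6. Proof of Theorem C

We now work over $\mathbb C$. In the next two lemmas, $K\subset GL(V)$ is a closed subgroup whose identity component $T$ is a torus, $J_0$ is a minimal twist of $K$, and $B=F_{J_0}(\mathcal O(K))$. The centre of $B$ is $\mathbb C$ [G1, Thm. 3.5]. Write $B=\bigoplus_\chi B_\chi$, where $T$ acts on $B_\chi$ by $\chi^{-1}$.

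**Lemma 6.1.** The algebra $B^T$ is finite-dimensional and semisimple, and $B_\chi=B^Tv_\chi$ for a unit $v_\chi$. Moreover, $B$ has a trace taking the value $1$ at $1$.

*Proof.* The algebra $B^T$ is a Galois object for the finite group $K/T$. By (G2), it is a product of matrix algebras permuted transitively, and so of equal size.

The weight grading of $\mathcal O(K)$ is strong. By exactness, so is that of $B$. Thus $B_\chi$ is an invertible $B^T$-bimodule. Since the blocks have equal size, it comes from an automorphism of $B^T$. So it has a two-sided free generator, which is a unit of $B$ because the grading is strong.

The normalized regular trace of $B^T$ is invariant under all automorphisms. Its composite with the projection $B\to B^T$ is therefore a trace. ∎

Let $\mathcal O=\mathbb C[t_{ij}]$ and $\mathcal U^m=(\mathcal O^{\otimes m})^*$. This is the algebra of natural linear endomorphisms of $W_1\otimes\dots\otimes W_m$, for polynomial representations $W_i$.

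Define algebra maps $\partial_i:\mathcal U^m\to\mathcal U^{m+1}$. For $1\le i\le m$, apply the coproduct in position $i$. Put
$$\partial_0\eta=J_0(1\otimes\eta)J_0^{-1},\qquad \partial_{m+1}\eta=J_0(\eta\otimes1)J_0^{-1},$$
where $J_0$ treats the $m$ factors on which $\eta$ acts as a single module. Let $\partial=\sum(-1)^i\partial_i$. The elements commuting with the diagonal action of $K$ form a subcomplex $\mathcal U_K^\bullet$, on which the conjugations by $J_0$ have no effect.

**Lemma 6.2.** The complex $\mathcal U^\bullet/\mathcal U_K^\bullet$ is acyclic.

*Proof.* Let $t_W$ be the coefficient matrix of a $K$-module $W$. By (1), the entrywise formula
$$t_W\triangleright b=Z_W\,b\,Z_W^{-1}$$
makes $B$ an $\mathcal O(K)$-module, and hence an $\mathcal O$-module. This is the Miyashita–Ulbrich action. It is equivariant for the conjugation action of $K$. On $\mathbb C1$ it is given by evaluation at the identity.

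The map $\eta\mapsto Z\eta Z^{-1}$, with $Z=Z_{W_1\otimes\dots\otimes W_m}$, identifies $\mathcal U^m$ with $\operatorname{Hom}_K(\mathcal O^{\otimes m},B)$, because $B^K=\mathbb C$. It takes $\mathcal U_K^m$ onto the scalar-valued maps. By (1), it takes $\partial$ to the differential of the standard complex computing $\operatorname{Ext}_{\mathcal O}(\mathbb C,B)$.

By averaging over a maximal compact subgroup of $K$, the cohomology of $\mathcal U^\bullet/\mathcal U_K^\bullet$ is a summand of $\operatorname{Ext}_{\mathcal O}(\mathbb C,B/\mathbb C1)$. It suffices to show that $B/\mathbb C1$ vanishes after localization at the identity.

Let $e\in\mathcal O(K)$ be the characteristic function of $T$. Localization allows us to replace $B$ by $e\triangleright B$, on which $\mathcal O(K)$ acts through $\mathcal O(T)$. Writing $Z_Wb=(t_W\triangleright b)Z_W$ in a weight basis gives
$$vb=(\chi\triangleright b)\,v\qquad(b\in e\triangleright B,\ v\in B_\chi).$$
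So $e\triangleright B$ is a submodule of the centralizer $C$ of $B^T$, on which $\chi$ acts as conjugation by $v_\chi$.

For each primitive central idempotent $f$ of $B^T$, the space $f(C\cap B_\psi)$ has dimension at most one. For fixed $\psi$, conjugation by $v_\chi$ permutes these spaces. A subgroup of finite index in the character lattice of $T$ therefore acts diagonally, so $C$ is a semisimple module for the lattice. Its invariants are central in $B$, hence scalar. Thus $C/\mathbb C1$ is a direct sum of one-dimensional modules supported away from the identity. ∎

*Proof of Theorem C.* Let $R$ be involutive of type $GL_n$. By Schur–Weyl duality, $E^{\otimes m}\mapsto V^{\otimes m}$ defines a classical fibre functor $F$ on polynomial representations, with $F(\tau)=R$. It extends to $\operatorname{Rep}GL_n$ by §2. By semisimplicity, its underlying linear functor is isomorphic to the forgetful functor. Identifying $E$ with $V$, we get $R=R_J$ for a twist $J$ of $GL(V)$.

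**Step 1: degeneration.** Suppose we have a closed subgroup $H\subset GL(V)$, a twist $J$ of $H$, and a cocharacter $\lambda$ centralizing $H$, such that $\lambda(s)R\lambda(s)^{-1}\to R_J$. Initially $H=GL(V)$ and $\lambda=1$.

A gauge transformation by $x\in\mathcal O(H)^*$ conjugates $R_J$ by $x_V\otimes x_V$, and $x_V$ commutes with $\lambda$. So after conjugating $R$ and shrinking $H$, we may assume that $J$ is minimal. If $H$ is reductive, we stop.

Otherwise take a Levi decomposition $H=U\rtimes H_1$, with projection $\pi:H\to H_1$. Filter $V$ by the powers of the augmentation ideal of $U$. Split this filtration compatibly with $H_1$ and $\lambda$, and let $\mu(s)$ act by $s^i$ on the $i$-th piece. Then $\mu(s)h\mu(s)^{-1}\to\pi(h)$ for $h\in H$, so $\mu$ contracts $R_J$ to $R_{\pi(J)}$. For large $N$, the cocharacter $\lambda^N\mu$ centralizes $H_1$ and contracts $R$ to $R_{\pi(J)}$.

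Since $\dim H_1<\dim H$, the process ends. We obtain a minimal twist $J_0$ of a reductive group $K$, and a cocharacter $\lambda$ centralizing $K$, with
$$R=R_{J_0}+(\text{terms of positive $\lambda$-weight}).$$
By Theorem B, $K^0$ is a torus.

**Step 2: comparison of twists.** Let $\varrho$ and $\varrho_0$ be the actions of $S_m$ on $V^{\otimes m}$ defined by $R$ and $R_{J_0}$. The operator
$$\theta_m=\frac1{m!}\sum_\sigma\varrho_0(\sigma)^{-1}\varrho(\sigma)$$
intertwines them. It equals $1$ plus terms of positive weight, so it is invertible.

The $\theta_m$ define a linear natural isomorphism $F\cong F_{J_0}$ on polynomial representations. The two monoidal structures differ by the operators $\theta_{a+b}(\theta_a\otimes\theta_b)^{-1}$. Transporting that of $F$ gives $R=R_{IJ_0}$, where $I\in\mathcal U^2$ is $1$ plus terms of positive weight. The associativity equation for $IJ_0$ is
$$\partial_1I\cdot\partial_3I=\partial_2I\cdot\partial_0I. \tag{4}$$
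A gauge transformation by $x\in\mathcal U^1$ replaces $I$ by $\partial_1x\cdot I\cdot(\partial_0x\,\partial_2x)^{-1}$, and conjugates $R$ by $x_V\otimes x_V$.

**Step 3: making $I$ invariant.** Suppose that the components of $I$ of weight less than $w$ lie in $\mathcal U_K^2$. Let $\eta$ be its component of weight $w$. Taking weight $w$ in (4) gives $\partial\eta\in\mathcal U_K^3$.

By Lemma 6.2, $\eta-\partial y\in\mathcal U_K^2$ for some $y\in\mathcal U^1$. We may take $y$ of weight $w$, since $\lambda$ commutes with $K$ and $J_0$. The gauge transformation $1+y$ replaces $\eta$ by $\eta-\partial y$ and leaves lower weights unchanged.

The product of these transformations over all $w$ converges, because only finitely many weights occur on each representation. So we may assume $I\in\mathcal U_K^2$. Then (4) is the ordinary twist equation. Hence $R_u=I^{-1}\tau I$ is an involutive solution that commutes with $K$ and contracts to $\tau$, and $R=J_0^{-1}R_uJ_0$.

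**Converse.** An operator $R_u$ as in the statement has type $GL_n$, because ranks of idempotents are constant in connected families. The operator $J_0^{-1}R_uJ_0$ is its image under the dimension-preserving monoidal functor $F_{J_0}$. So it is also an involutive solution of type $GL_n$. ∎

## 7. Proofs of the corollaries

*Corollary D(1).* The algebra $C$ is an equivariant quotient of $S(W)$ for some finite-dimensional $G$-module $W$. So $F_J(C)$ is a quotient of $F_J(S(W))=A(R_J)$, which is noetherian by Theorem A. The algebras $\mathcal O(G)_J$ and $\mathcal O(G)^J$ arise from $C=\mathcal O(G)$, with the translation actions of $G$ and $G\times G$ respectively. ∎

*Corollary D(2).* The squared antipode is conjugation by the Drinfeld element $u$ [EG, §3]. Up to inversion, $u$ is the natural automorphism of $F=F_J$ determined by
$$F(\mathrm{ev}')(x\otimes y)=F(\mathrm{ev})(y\otimes u_Wx),$$
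where $\mathrm{ev}:W^*\otimes W\to\mathbb C$ and $\mathrm{ev}':W\otimes W^*\to\mathbb C$ are the evaluations.

We show that each $u_W$ is unipotent. Since $W$ factors through an algebraic quotient, we may assume that $G$ is algebraic. We may pass to the support of $J$. By naturality we need only consider simple modules, so we may also divide by the unipotent radical. Repeating these two steps, we reach a minimal twist of a reductive group.

By Theorem B and Lemma 6.1, $B$ now has a trace with value $1$ at $1$. In dual bases of $W$ and $W^*$, (1) gives
$$\sum_iZ_W(x)_i\,Z_{W^*}(y)_i=F(\mathrm{ev}')(x\otimes y),\qquad\sum_iZ_{W^*}(y)_i\,Z_W(x)_i=F(\mathrm{ev})(y\otimes x).$$
Applying the trace shows that $u_W=1$ in this case. ∎

*Corollary E.* A full multiplicity ergodic action of a compact Lie group is given by a unitary twist $J$ [Was]. Its weakly dense algebra of finite vectors is $B=F_J(\mathcal O(G))$, where $G$ is the complexification of the group. For an action on a factor, $B$ has centre $\mathbb C$.

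Let $\varphi$ be an $R$-linear endomorphism of $F_JW$. By Lemma 2.2, $\zeta=Z_W\varphi Z_W^{-1}$ has scalar entries. As in Step 1 of Proposition 5.1, $\zeta$ is $G$-linear, and then $\varphi=\zeta$ by (1). So the commutant of $\mathfrak a_W$ is $\operatorname{End}_GW$.

Since $r_{W,E}$ is unitary and its inverse has legs in $\mathfrak a_W$, the algebra $\mathfrak a_W$ is closed under adjoints. By the double commutant theorem, it is the span of $G$ in $\operatorname{End}W$. So $J$ is minimal by Lemma 2.3, and Theorem B applies. ∎
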